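\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Solvability of the $p$-Laplace equation for arbitrary Radon measures and a nonlinear Runge theorem}
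\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The comparison and potential estimates for $-\Delta_pu=\mu$ are local and make sense for every Radon measure. The existence theory, by contrast, has required $\mu$ to be finite or to satisfy a growth condition. We show that no such condition is needed. For $n\ge2$ and $1<p<\infty$, the equation has a solution in every open set $\Om\subset\RR^n$ for every signed Radon measure on $\Om$. In particular, every nonnegative Radon measure is the Riesz measure of a $p$-superharmonic function. Along the way we prove that Runge's approximation theorem holds for $p$-harmonic functions in every dimension, under the classical necessary and sufficient topological condition. For linear equations Runge approximation is equivalent to unique continuation, which is not known for the $p$-Laplacian when $n\ge3$. Our proof avoids it by using rapidly oscillating solutions, which make a ball behave like a perfect conductor if $p>2$ and like a perfect insulator if $p<2$.
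\end{abstract}

\tableofcontents

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
-\Delta_pu:=-\dv A(\nabla u)=\mu,\qquad A(\xi)=|\xi|^{p-2}\xi,
\end{equation}
in an arbitrary open set $\Om\subset\RR^n$, where $n\ge2$ and $1<p<\infty$. The datum $\mu$ is a signed Radon measure on $\Om$, that is, a distribution of order zero. Thus $|\mu|$ is finite on compact subsets of $\Om$, but it may grow at any rate near $\partial\Om$ and at infinity.

The local behavior of solutions is now well understood. They are controlled by Wolff potentials of $\mu$ \cite{KM94}, and their gradients by Riesz potentials \cite{DM,KuM,DZ}. The last open range of the gradient estimate, $1<p\le\frac{3n-2}{2n-1}$, was settled by Nguyen and Phuc \cite{NP} by means of a new comparison estimate. All these results involve $\mu$ only in a ball. They do not say which measures actually occur in \eqref{eq}.

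The known existence theorems need global hypotheses. Finite measures are treated in \cite{BG,KM92,DMOP,Kil}, and integrable data in unbounded domains in \cite{B6}. For $\mu\ge0$ and $\Om=\RR^n$, a nonnegative solution exists exactly when
\begin{equation}\label{tail}
\int_1^\infty\left[\frac{\mu(B_t(0))}{t^{n-p}}\right]^{\frac1{p-1}}\frac{dt}t<\infty;
\end{equation}
see \cite{PV}. If \eqref{tail} fails, the solutions of the Dirichlet problems in large balls diverge. Data of unrestricted growth have been allowed when the equation contains an absorption term, which supplies local bounds \cite{Bre,BGV,BV}. For $p=2$, on the other hand, \eqref{eq} is solvable for every $\mu$ by the method of Weierstrass and Mittag-Leffler: one corrects the potentials of the pieces of $\mu$ by harmonic functions and adds them up. As far as we know, the corresponding question for $p\ne2$ has been open, even for $\Om=\RR^n$ and smooth $\mu$.

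We use the local form of the notion of solution in \cite{BG}. Let $T_\lambda(t)=\max\{-\lambda,\min\{t,\lambda\}\}$. If $u$ is finite a.e. and $T_\lambda(u)\in W^{1,p}_\loc$ for all $\lambda>0$, then $\nabla u$ is defined to be $\nabla T_\lambda(u)$ on $\{|u|<\lambda\}$.

\begin{definition}
Such a function $u$ is an \emph{approximable solution} of \eqref{eq} if there are open sets $\Om_j\uparrow\Om$, smooth functions $f_j$, and solutions $u_j\in W^{1,p}_\loc(\Om_j)$ of $-\Delta_pu_j=f_j$ with the following properties. We have $u_j\to u$ a.e., $A(\nabla u_j)\to A(\nabla u)$ in $L^1_\loc(\Om)$, and
\begin{equation}\label{fj}
f_j\to\mu\ \text{ in }\mathcal D'(\Om),\qquad \limsup_{j\to\infty}\int_K|f_j|\,dx\le|\mu|(K)\ \text{ for all compact }K\subset\Om.
\end{equation}
\end{definition}

An approximable solution satisfies \eqref{eq} in the sense of distributions. Our first main result answers the existence question in full.

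\begin{theorem}\label{exist}
Let $n\ge2$, $1<p<\infty$, and let $\Om\subset\RR^n$ be open. For every signed Radon measure $\mu$ on $\Om$, equation \eqref{eq} has an approximable solution $u$. If $\mu\ge0$, then $u$ can be taken $p$-superharmonic in $\Om$. If $\mu\in L^\infty_\loc(\Om)$, then $u$ can be taken in $C^{1,\alpha}_\loc(\Om)$ for some $\alpha=\alpha(n,p)>0$.
\end{theorem}

For example, poles with arbitrary fluxes can be prescribed on any set without accumulation points in $\Om$. This is the $p$-harmonic form of Weierstrass' theorem on the zeros of holomorphic functions.

Our second main result is the approximation theorem behind Theorem \ref{exist}.

\begin{theorem}\label{runge}
Let $n\ge2$, $1<p<\infty$, and let $D\subset\Om$ be open subsets of $\RR^n$. The following are equivalent.
\begin{itemize}
\item[(i)] Every $p$-harmonic function in $D$ is the limit in $C^1_\loc(D)$ of $p$-harmonic functions in $\Om$.
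\item[(ii)] The set $\Om\setminus D$ has no compact connected component.
\end{itemize}
\end{theorem}

For $p=2$ both theorems are classical; see \cite[Section 4.4]{Hor}. \emph{We therefore assume from now on that $p\ne2$.} For linear elliptic equations, Lax \cite{Lax} and Malgrange \cite{Mal} showed by duality that the Runge property is equivalent to unique continuation for the adjoint. Neither ingredient is available here: the solutions do not form a vector space, and unique continuation for $p$-harmonic functions is a well-known open problem when $n\ge3$ (see \cite{GM}).

By Theorem \ref{runge}, a function that is $p$-harmonic in a ball is a limit of entire $p$-harmonic functions. We record two further consequences. The first is the analogue of Birkhoff's theorem on universal entire functions.

\begin{corollary}\label{univ}
\textup{(a)} There is a $p$-harmonic function in $\RR^n$ whose translates are dense, for locally uniform convergence, among all $p$-harmonic functions in $\RR^n$.

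\textup{(b)} Every open set $\Om\ne\RR^n$ carries a $p$-harmonic function that is unbounded near each point of $\partial\Om$.
\end{corollary}

We now describe the proofs. To continue a solution into a ball one would normally have to match both its values and its flux on the sphere. The linearization of \eqref{eq} at a solution $W$ has conductivity $|\nabla W|^{p-2}$. We take an oscillating solution with $|\nabla W|\simeq|x|^{-N}$, where $N$ is large. The unit ball is then an almost perfect conductor if $p>2$, and an almost perfect insulator if $p<2$. In the first case only the values have to be matched, and in the second case only the flux. Moreover, the linearized equation has a drift of size $|p-2|N$, which transports perturbations along rays. Hence the one remaining datum can be prescribed from near the center. This continues a solution, up to a small error, into a ball with a thin neighborhood of a diameter removed (Proposition \ref{ball}).

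The singularities that remain are then pushed out of the domain along thin tubes, as in Runge's original argument. We choose tubes of small $|\mu|$-measure and discard $\mu$ on them. Afterwards we restore it by a comparison estimate that is insensitive to the size of the solution in the tubes (Lemma \ref{comp}).

Separable solutions such as $W$ go back to Krol' \cite{Kro}; see also \cite{KV}. Their flat analogues were used by Wolff \cite{Wol} to disprove the Fatou theorem, and by Salo and Zhong \cite{SZ} in an inverse problem. The identities for the modulus and the argument of $\nabla W$ in Lemma \ref{wave} are perturbations of classical planar ones. Lemma \ref{comp} is a qualitative relative of \cite[Theorem 1.2]{NP} without boundary conditions, and it uses the truncation method of \cite{BG}.

\section{Comparison estimates}

Set $\cG(\xi,\eta)=(A(\xi+\eta)-A(\xi))\cdot\eta$. It is standard that, with constants depending on $p$,
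\begin{equation}\label{G}
\cG(\xi,\eta)\simeq(|\xi|+|\eta|)^{p-2}|\eta|^2\simeq|A(\xi+\eta)-A(\xi)|\,|\eta|.
\end{equation}
Writing $\cG=\cG(\xi,\eta)$, we deduce that $|\eta|^p\lesssim\cG+|\xi|^p$ and
\begin{equation}\label{Glow}
|\eta|\lesssim\cG^{1/p}\quad\text{if }p>2,\qquad |\eta|\lesssim\cG^{1/p}+\cG^{1/2}|\xi|^{\frac{2-p}2}\quad\text{if }p<2.
\end{equation}
By distinguishing whether or not $|\xi-\xi'|\le c|\eta|$ for a small $c$, we also get from \eqref{G} the familiar inequality of Young type
\begin{equation}\label{young}
|A(\xi)-A(\xi')|\,|\eta|\le\tfrac12\cG(\xi,\eta)+C\,\cG(\xi',\xi-\xi').
\end{equation}

Fix $\delta\in(0,p-1)$ so small that
$$s:=(p-1)(1+\delta)<\min\{p,s_1\},\qquad\text{where } s_1:=\tfrac n{n-1}(p-1-\delta).$$
We measure functions by
$$\|u\|_E:=\Big(\int_E|u|^s\,dx\Big)^{1/\max\{s,1\}},$$
which satisfies the triangle inequality.

We shall use the weak comparison principle and the following interior estimate \cite{DiB,Tol}. If $u\in W^{1,p}_\loc(O)$ solves $-\Delta_pu=f$ and $\|f\|_{L^\infty(O)}+\|u\|_O\le L$, then
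\begin{equation}\label{C1a}
\|u\|_{C^{1,\alpha}(O')}\le C(n,p,L,O,O')\qquad\text{for }O'\Subset O.
\end{equation}

\begin{lemma}\label{cacc}
Let $O'\Subset O$ be bounded open sets. Suppose that $f\in L^\infty(O)$, $u\in W^{1,p}_\loc(O)$, and
\begin{equation}\label{hyp}
-\Delta_pu=f\ \text{ in }O,\qquad \|f\|_{L^1(O)}+\|u\|_O\le L.
\end{equation}
Then, for some $s_2=s_2(n,p)>p-1$,
$$\int_{O'}\Big(\frac{|\nabla u|^p}{(1+|u|)^{1+\delta}}+|u|^{s_1}+|\nabla u|^{s_2}\Big)dx\le C(n,p,L,O,O').$$
\end{lemma}

\begin{proof}
As in \cite[Lemma 2.1]{NP}, we test with $\operatorname{sign}(u)[1-(1+|u|)^{-\delta}]\phi^p$, where $\phi$ is a cutoff function. This gives
$$\int\frac{|\nabla u|^p\phi^p}{(1+|u|)^{1+\delta}}\,dx\lesssim\int|f|\phi^p\,dx+\int(1+|u|)^s|\nabla\phi|^p\,dx.$$
Hence $(1+|u|)^{(p-1-\delta)/p}$ is locally bounded in $W^{1,p}$, and so in $L^{pn/(n-1)}$. This bounds the second term. The third is bounded by H\"older's inequality as soon as $(1+\delta)s_2/(p-s_2)\le s_1$, which holds for $s_2$ close to $p-1$.
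\end{proof}

\begin{lemma}\label{comp}
Let $O$ be a bounded connected open set, let $K\subset O$ be compact, and let $L>0$. There is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$, depending only on $n,p,O,K,L$, with the following property. If $u$ is as in Lemma \ref{cacc}, $z\in W^{1,p}_\loc(O)$, and
\begin{equation}\label{level}
\int_{O\cap\{a<z<a+1\}}\cG(\nabla u,\nabla z)\,dx\le\ep\qquad\text{for all }a\in\RR,
\end{equation}
then $\|z-c\|_K\le\omega(\ep)$ for some $c\in\RR$. If $z=0$ on a ball $B_0\Subset O$, one can take $c=0$, with $\omega$ depending also on $B_0$.
\end{lemma}

\begin{proof}
The last assertion follows from the first one applied to $K\cup\overline{B_0}$. For the first, cover $K$ by finitely many balls compactly contained in $O$ whose union is connected. The constants belonging to two overlapping balls can be compared on their intersection, so it suffices to treat one ball $B\Subset O$. Subtracting a constant, we assume that $0$ is a median of $z$ in $B$. Write $\cG=\cG(\nabla u,\nabla z)$.

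Let $m=1+|u|+z^+$. Then $|\nabla m|^p\lesssim\cG+|\nabla u|^p$, so Lemma \ref{cacc} and \eqref{level} give
$$\int_B\frac{|\nabla m|^p}{m^{1+\delta}}\,dx\le C+C\int_B\frac{\cG}{(1+|z|)^{1+\delta}}\,dx\le C(1+\ep).$$
Also, $m\le C$ on a subset of $B$ of measure at least $|B|/4$. We apply the Sobolev--Poincar\'e inequality to $m^{(p-1-\delta)/p}$, and argue in the same way with $z^-$. This yields
\begin{equation}\label{zs1}
\int_B|z|^{s_1}dx\le C(1+\ep)^{\frac n{n-1}}.
\end{equation}
So $\omega$ can be taken finite.

Next let $\lambda\ge1$ and $\phi=T_1(z)\min\{1,(2-|u|/\lambda)^+\}$. Since $0$ is a median of $\phi$,
$$\int_B|\phi|\,dx\le C\int_{B\cap\{|z|<1,\,|u|<2\lambda\}}|\nabla z|\,dx+\frac C\lambda\int_{B\cap\{|u|<2\lambda\}}|\nabla u|\,dx.$$
By Lemma \ref{cacc}, the integral of $|\nabla u|^p$ over $B\cap\{|u|<2\lambda\}$ is at most $C\lambda^{1+\delta}$. Using \eqref{Glow} and \eqref{level}, we obtain
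$$\int_B|T_1(z)|\,dx\le C(\lambda)(\ep^{1/p}+\ep^{1/2})+C\lambda^{\frac{1+\delta}p-1}+C\lambda^{-s}.$$
Since $1+\delta<p$, the left side tends to $0$ with $\ep$, uniformly in $u$ and $z$. By \eqref{zs1} and $s<s_1$, the same is true of $\|z\|_B$.
\end{proof}

\begin{remark}\label{L1}
Suppose that $u,v\in W^{1,p}(D)$ have data $f,f'\in L^\infty(D)$ in a bounded open set $D$, and that $z=v-u\in W^{1,p}_0(D)$. Extend $z$ by zero. Then \eqref{level} holds with $\ep=\|f-f'\|_{L^1(D)}$. To see this, test the difference of the equations with $\int_0^z\mathbf 1_{(a,a+1)}(t)\,dt$.
\end{remark}

To reach general measures we shall work with a whole sequence of bounded data at once.

\begin{definition}
Let $D$ be open and let $\bff=(f_k)$ be a sequence in $L^\infty(\RR^n)$ that is bounded in $L^1_\loc(D)$. An \emph{$\bff$-solution} in $D$ is a sequence $\bu=(u_k)$ in $W^{1,p}_\loc(D)$ such that $-\Delta_pu_k=f_k$ in $D$ and $\sup_k\|u_k\|_K<\infty$ for every compact $K\subset D$. An $\bff$-solution \emph{near} a compact set is one in some open neighborhood of that set.
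\end{definition}

If $D$ is bounded and $\bff$ is bounded in $L^1(D)$, then the solutions $u_k\in W^{1,p}_0(D)$ of the Dirichlet problems form an $\bff$-solution. This follows from Remark \ref{L1} and Lemma \ref{comp} with $u=0$.

\section{Continuation of solutions into a ball}

In this section we write $x=(x',x_n)$ and $r=|x|$, and $B$ denotes the open unit ball until Proposition \ref{ball}. We fix $\tau\in(0,1/20)$, and $N$ is a large parameter. Constants may depend on $n,p,\tau$, but never on $N$.

Let $S(\xi)=\mathrm{Id}+(p-2)|\xi|^{-2}\xi\otimes\xi$ and $Qv=S(\nabla v):D^2v$, so that $\Delta_pv=|\nabla v|^{p-2}Qv$. Suppose that $W$ is smooth and $p$-harmonic with $g=|\nabla W|>0$, and put $\nu=\nabla W/g$. The linearization of $Q$ at $W$ is
$$\cL\phi=S(\nu):D^2\phi+\frac{2(p-2)}g\big(\nabla g-(\nu\cdot\nabla g)\nu\big)\cdot\nabla\phi.$$
It is unchanged when $W$ is multiplied by a positive constant, and
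\begin{equation}\label{divform}
\dv\big(DA(\nabla W)\nabla\phi\big)=g^{p-2}\cL\phi,\qquad \cL(\partial_iW)=0.
\end{equation}
We write $\langle\xi,\eta\rangle_S=S(\nu)\xi\cdot\eta$.

\begin{lemma}\label{wave}
Let $\mathcal C=\{\tau\le r\le2,\ |x'|\ge\tau r\}$. For large $N$ there are a smooth $p$-harmonic function $W$ and a smooth map $Y$ with values in $\partial B$, both defined near $\mathcal C$, such that the following hold in $\mathcal C$, with $\ell=\log g$:
\begin{gather}
g\simeq r^{-N},\qquad N|W|+N^{-1}|D^2W|\lesssim g,\qquad|\nabla\ell|\simeq N,\qquad|D^2\ell|\lesssim N^2,\label{W1}\\
\cL\ell=(p-2)\langle\nabla\ell,\nabla\ell\rangle_S+O(N),\label{W2}\\
N|Y-x/r|+|\nabla Y|+N^{-1}|D^2Y|+|\cL Y|\lesssim1.\label{W3}
\end{gather}
\end{lemma}

\begin{proof}
Write $x'=\rho\,\mathbf e$ with $|\mathbf e|=1$, $\rho=r\sin t$, and $x_n=r\cos t$. Let $e_r,e_t$ be the unit vectors in the directions of increasing $r$ and $t$. On the interval $\{t\in(0,\pi):\sin t\ge\tau/2\}$ consider the system
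\begin{align*}
m'\cos\psi-\psi'\sin\psi&=(1-N)\sin\psi,\\
(p-1)m'\sin\psi+\psi'\cos\psi&=\big(N(p-1)-n+1\big)\cos\psi-(n-2)\cot t\,\sin\psi,
\end{align*}
with $m(\pi/2)=0$ and $\psi(\pi/2)=\pi(p-1)N/p$. Its determinant is
$$d(\psi)=\cos^2\psi+(p-1)\sin^2\psi=\tfrac p2+\tfrac{2-p}2\cos2\psi>0.$$
Solving for the derivatives, we find
$$m'=\frac{N(p-2)\sin\psi\cos\psi}{d(\psi)}+O(1),\qquad\psi'=\frac{N(p-1)}{d(\psi)}+O(1).$$
Here the terms $O(1)$ are smooth functions of $(t,\psi)$, periodic in $\psi$ and independent of $N$. So the solution exists on the whole interval, and $|m''|+|\psi''|\lesssim N^2$. The two functions
$$m-\frac{p-2}{2(p-1)}\sin^2\psi\qquad\text{and}\qquad\frac p2\psi+\frac{2-p}4\sin2\psi-N(p-1)t$$
have bounded derivatives and are bounded at $t=\pi/2$. Therefore
\begin{equation}\label{mpsi}
m=O(1),\qquad\psi=\frac{2(p-1)N}p\,t+O(1).
\end{equation}

Set $W=(1-N)^{-1}r^{1-N}e^m\cos\psi$. The first equation of the system gives
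$$\nabla W=r^{-N}e^m(\cos\psi\,e_r+\sin\psi\,e_t),$$
and the second says that $\dv A(\nabla W)=0$. Thus $\ell=m-N\log r$, and \eqref{W1} follows.

Let $\theta=\psi+t$, so that $W_{x_n}+iW_\rho=e^{\ell+i\theta}$. The vectors $\nu$ and $\nabla g$ are tangent to the meridian half-planes, on which $\mathbf e$ is constant. Hence $\cL\mathbf e=\Delta\mathbf e=-(n-2)\rho^{-2}\mathbf e$, and $\langle\nabla\phi,\nabla\mathbf e\rangle_S=0$ for every axially symmetric $\phi$. By \eqref{divform} we have $\cL W_{x_n}=0$ and $\cL(W_\rho\mathbf e)=0$, so $\cL W_\rho=(n-2)\rho^{-2}W_\rho$. Thus $\cL e^{\ell+i\theta}=O(g)$, which means that
\begin{equation}\label{lth}
\cL\ell=\langle\nabla\theta,\nabla\theta\rangle_S-\langle\nabla\ell,\nabla\ell\rangle_S+O(1),\qquad
\cL\theta=-2\langle\nabla\ell,\nabla\theta\rangle_S+O(1).
\end{equation}
Use the subscripts $1$ and $2$ for derivatives along $(\cos\theta,\sin\theta)=\nu$ and $(-\sin\theta,\cos\theta)$ in the $(x_n,\rho)$-plane. In this frame $S(\nu)=\operatorname{diag}(p-1,1)$. The symmetry of $D^2W$ and the equation $QW=0$ read
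$$\theta_1=\ell_2,\qquad\theta_2=-(p-1)\ell_1+O(1).$$
Consequently
$$\langle\nabla\ell,\nabla\theta\rangle_S=O(N),\qquad\langle\nabla\theta,\nabla\theta\rangle_S=(p-1)\langle\nabla\ell,\nabla\ell\rangle_S+O(N).$$
Now \eqref{lth} gives \eqref{W2} and $\cL\theta=O(N)$.

Finally, let $\Theta=\frac p{2(p-1)N}\theta$ and $Y=(\mathbf e\sin\Theta,\cos\Theta)$. By \eqref{mpsi}, $\Theta=t+O(1/N)$. We also have $|\nabla\Theta|+N^{-1}|D^2\Theta|+|\cL\Theta|\lesssim1$, and \eqref{W3} follows.
\end{proof}

The next lemma perturbs $W$ so as to prescribe either its values or its flux on the sphere. Let
$$P=\{x\in\overline B:|x'|\ge5\tau\},\qquad\Gamma=P\cap\partial B.$$

\begin{lemma}\label{control}
Let $M\ge1$. If $p>2$, let $h$ be given with $\|h\|_{C^2(\RR^n)}\le M$. If $p<2$, let $\sigma$ be given with $\|\sigma\|_{L^\infty(\partial B)}\le M$. There are $C$ and $N_0$, depending only on $n,p,\tau,M$, such that for $N\ge N_0$ there is a function $V$, $p$-harmonic near $P$, with
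\begin{equation}\label{V}
C^{-1}r^{-N}\le|\nabla V|\le Cr^{-N}\qquad\text{in }P
\end{equation}
and with the following properties.
\begin{itemize}
\item[(i)] If $p>2$, then $|V-h|\le C/N$ on $\Gamma$.
\item[(ii)] If $p<2$, then $|V|\le C/N$ on $\Gamma$, and
\begin{equation}\label{flux}
\Big|\int_\Gamma\big(A(\nabla V)\cdot x-\sigma\big)\zeta\,d\mathcal H^{n-1}\Big|\le\frac CN\|\zeta\|_{C^2(\RR^n)}
\end{equation}
for every $\zeta\in C^2(\RR^n)$ that vanishes on $\{|x'|\le5\tau\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U=\Lambda W$, where $\Lambda\ge1$ will be chosen independently of $N$. Until it is fixed, constants do not depend on $\Lambda$ or $M$. Put
$$\cR=\{\tau<r<1+2/N,\ |x'|>\tau r\},\qquad\cR'=\{3\tau/2\le r\le1,\ |x'|\ge2\tau r\}.$$
In $\cR$ we have $g\gtrsim1$ and $|\ell|\lesssim N$. Also $P\subset\cR'$.

If $p>2$, set $F=0$ and $w_0=h\circ Y$. If $p<2$, set $w_0=0$ and
$$F(x)=-\sigma(x/r)\beta(r),\qquad\text{where }\beta\in C_0^\infty((3\tau,4\tau)),\quad\int\beta(r)r^{n-1}dr=1.$$
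Let $V\in U+w_0+W^{1,p}_0(\cR)$ solve $-\Delta_pV=F$ in $\cR$, and let $w=V-U$. Note that $F=0$ near $P$.

\medskip\noindent\emph{Step 1: Barriers.} By Taylor's formula and \eqref{W1}, if $|\nabla\phi|\le\Lambda g/2$ then
\begin{equation}\label{taylor}
|Q(U+\phi)-\cL\phi|\le C(\Lambda g)^{-1}|\nabla\phi|\big(N|\nabla\phi|+|D^2\phi|\big).
\end{equation}
By \eqref{W2}, for every real $\gamma$,
\begin{equation}\label{power}
\cL g^\gamma=\gamma g^\gamma\big[(\gamma+p-2)\langle\nabla\ell,\nabla\ell\rangle_S+O(N)\big].
\end{equation}
In particular, $\cL g^\gamma\le-cN^2g^\gamma$ for large $N$ if $\gamma$ is fixed strictly between $0$ and $2-p$. Let $M_1\ge M$ be a constant to be chosen.

Suppose first that $p>2$. Fix $\gamma$ with $\max\{-1,2-p\}<\gamma<0$, and $C_1$ with $\ell/N\le C_1$ in $\cR$. Set
$$\phi=\frac{M_1}N\Big(g^\gamma+C_1-\frac\ell N\Big),\qquad\phi^\pm=w_0\pm\phi.$$
Then $0\le\phi\le CM_1/N$ and $|\nabla\phi^\pm|+N^{-1}|D^2\phi^\pm|\le CM_1$. From \eqref{W2}, \eqref{W3}, \eqref{taylor} and \eqref{power} we get, if $\Lambda/M_1$ is large,
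$$\pm Q(U+\phi^\pm)\le CM-cM_1(1+Ng^\gamma)+CM_1^2N(\Lambda g)^{-1}.$$
The right side is negative if we choose first $M_1$ and then $\Lambda$ large.

Suppose next that $p<2$. Fix $\gamma$ with $\max\{0,3-2p\}<\gamma<2-p$. By \eqref{power} there is a constant $C_1$ such that $\gamma_N=2-p-C_1/N$ satisfies $\cL g^{\gamma_N}\le-Ng^{\gamma_N}$ for large $N$. Observe that $g^{\gamma_N}\simeq g^{2-p}$. Set
$$\phi=\frac{M_1\Lambda^{2-p}}N\big(g^\gamma+g^{\gamma_N}\big),\qquad\phi^\pm=\pm\phi.$$
Then $N\phi+|\nabla\phi|+N^{-1}|D^2\phi|\le CM_1(\Lambda g)^{2-p}$. If $\Lambda^{p-1}/M_1$ is large, we obtain
\begin{align*}
\pm Q(U+\phi^\pm)&\le-cM_1\Lambda^{2-p}(Ng^\gamma+g^{2-p})+CM_1^2N(\Lambda g)^{3-2p}\\
&\le-cM_1(\Lambda g)^{2-p}.
\end{align*}
Hence $\pm\Delta_p(U+\phi^\pm)\le-c'M_1\le-\sup|F|$, again if we choose first $M_1$ and then $\Lambda$ large.

In both cases the comparison principle gives
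\begin{equation}\label{wbound}
|w-w_0|\le\phi\qquad\text{in }\cR.
\end{equation}

\medskip\noindent\emph{Step 2: Gradient bounds.} Let $x_0\in\cR'$ and $g_0=\Lambda g(x_0)$. For $|y|<1$ put
$$\hat U(y)=\frac N{g_0}\big(U(x_0+y/N)-U(x_0)\big),\qquad\hat w(y)=\frac N{g_0}\big(w(x_0+y/N)-w(x_0)\big).$$
Then $|\nabla\hat U|\simeq1$ and $|D^2\hat U|\lesssim1$. Moreover $-\Delta_p(\hat U+\hat w)=\hat F$, where $\hat F(y)=N^{-1}g_0^{1-p}F(x_0+y/N)$. By \eqref{wbound},
$$\kappa:=\sup|\hat w|+\sup|\hat F|\le CM_1g_0^{-\min\{1,p-1\}},$$
which is small if $\Lambda$ is large. By \eqref{C1a}, $\hat w$ is bounded in $C^{1,\alpha}(B_{3/4})$. Interpolation then gives $|\nabla\hat w|\le|\nabla\hat U|/2$ in $B_{1/2}$. Thus $\hat w$ solves
$$-\dv(a\nabla\hat w)=\hat F,\qquad a=\int_0^1DA(\nabla\hat U+t\nabla\hat w)\,dt,$$
where $a$ is uniformly elliptic and uniformly H\"older continuous in $B_{1/2}$. It follows that $|\nabla\hat w(0)|\le C\kappa$; see \cite[Theorem 8.32]{GT}.

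We now fix $\Lambda$ and allow constants to depend on $M$. We have shown that, in $\cR'$,
\begin{equation}\label{gradw}
|\nabla w|\le\tfrac12|\nabla U|,\qquad\text{and}\qquad|\nabla w|\le Cg^{2-p}\ \text{ if }p<2.
\end{equation}
This proves \eqref{V}. On $\Gamma$ we have $|U|+\phi+|Y-x|\le C/N$. So \eqref{wbound} proves (i) and the first part of (ii).

\medskip\noindent\emph{Step 3: The flux.} Let $p<2$ and $\|\zeta\|_{C^2}\le1$. Let $c_N$ be the supremum of $\phi$ over $\cR\cap\{r\ge3\tau\}$. By \eqref{wbound}, the functions $(\pm w-c_N)^+\in W^{1,p}_0(\cR)$ vanish on the support of $F$. Testing the difference of the equations for $V$ and $U$ with them, we get $|w|\le c_N$. Together with \eqref{wbound} this gives
\begin{equation}\label{wsmall}
|w|g^{p-2}\le\frac CN\ \text{ in }\cR,\qquad|w|g^{p-2}\le\frac CN\Big(\frac23\Big)^{N(2-p)}\ \text{ in }\cR\cap\{r\le2\tau\}.
\end{equation}

Let $\varphi=\chi(r)\zeta(Y)$, where $\chi$ is smooth, $\chi=0$ for $r\le3\tau/2$, and $\chi=1$ for $r\ge2\tau$. In $\overline B$ this function is supported in $\cR'$. By \eqref{W3} we have $|\nabla\varphi|\le C$ and $|\cL\varphi|\le CN$, and $|\cL\varphi|\le C$ for $r>2\tau$. With $J=A(\nabla V)-A(\nabla U)$, the equations give
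\begin{equation}\label{green}
\int_{\partial B}(J\cdot x)\varphi\,d\mathcal H^{n-1}=\int_BJ\cdot\nabla\varphi\,dx-\int_BF\varphi\,dx.
\end{equation}
By \eqref{gradw}, $J=DA(\nabla U)\nabla w+O(g^{1-p})$, and the integral of $g^{1-p}$ over $\cR'$ is $O(1/N)$. By \eqref{divform} and \eqref{wsmall},
\begin{align*}
\int_BDA(\nabla U)\nabla w\cdot\nabla\varphi\,dx&=\int_{\partial B}w\,DA(\nabla U)\nabla\varphi\cdot x\,d\mathcal H^{n-1}-\int_Bw(\Lambda g)^{p-2}\cL\varphi\,dx\\
&=O(1/N).
\end{align*}
Since $\zeta(Y)=\zeta(x/r)+O(1/N)$ and $J$ is bounded on $\cR'\cap\partial B$, identity \eqref{green} becomes
$$\int_\Gamma(J\cdot x)\zeta\,d\mathcal H^{n-1}=\int_\Gamma\sigma\zeta\,d\mathcal H^{n-1}+O(1/N).$$
It remains to consider the flux of $U$. We multiply $\zeta$ by a cutoff function supported in $B_2$ and apply the divergence theorem \emph{outside} $B$. This gives
$$\Big|\int_\Gamma(A(\nabla U)\cdot x)\zeta\,d\mathcal H^{n-1}\Big|\le C\int_1^2r^{-N(p-1)}dr\le\frac CN,$$
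and \eqref{flux} follows.
\end{proof}

We can now carry out the continuation.

\begin{proposition}\label{ball}
Let $B$ be any open ball, $I$ a closed diameter of $B$, and $\cN$ an open set containing $I$. Suppose that $\bff$ is bounded in $L^1(\RR^n)$ and that all $f_k$ vanish in a fixed neighborhood of $\overline B$. Let $\bu$ be an $\bff$-solution near a compact set $E$, and let $K\subset E\setminus(\overline B\cup\cN)$ be compact. Then for every $\ep>0$ there is an $\bff$-solution $\bv$ near $(E\cup\overline B)\setminus\cN$ such that
$$\sup_k\|v_k-u_k\|_K\le\ep.$$
\end{proposition}

\begin{proof}
We may enlarge $B$ slightly and keep the hypotheses. So it suffices to find $\bv$ in an open set containing $(E\cup B)\setminus\cN$. We normalize $B$ to be the unit ball, with $I$ on the $x_n$-axis. Choose $\tau$ so small that $f_k=0$ in $B_{1+2\tau}$, that $K\cap B_{1+2\tau}=\emptyset$, and that
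$$\cN_0:=\{x:\dist(x,I)\le6\tau\}\subset\cN.$$
Let $\bu$ be defined in the bounded open set $D$, and take an open set $D_0$ with $E\subset D_0\Subset D$. We construct $\bv$ in
$$D_1=(D_0\cup B)\setminus\cN_0.$$
We drop the index $k$. \emph{All constants and all choices of parameters below are independent of $k$.}

Let $\tilde u$ be the product of $u$ with a fixed function in $C_0^\infty(D)$ that equals $1$ near $\overline{D_0}$. By \eqref{C1a}, $\tilde u$ is bounded in $C^{1,\alpha}(B_{1+\tau})$. Put $\sigma=A(\nabla\tilde u)\cdot x$ on $\partial B$.

\medskip\noindent\emph{Step 1: An approximate solution.} Let $\chi_N=(1-N(1-r))^+$ on $\overline B$. This function is supported in the layer $\Sigma=\{1-1/N\le r\le1\}$. We define a function $\Psi$ on $\RR^n\setminus\cN_0$.

If $p>2$, let $\eta\in(0,1)$. By mollification there is $h$ with $\|h-\tilde u\|_{C^1(B_{1+\tau})}\le\eta$ and $\|h\|_{C^2(\RR^n)}\le M(\eta)$. Let $V$ be given by Lemma \ref{control}(i). Fix $\chi\in C_0^\infty(B_{1+\tau})$ with $\chi=1$ on $\overline B$, and set
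$$\Psi=\tilde u+\chi(h-\tilde u)\ \text{ outside }B,\qquad\Psi=V+\chi_N(h-V)\ \text{ in }B\setminus\cN_0.$$
If $p<2$, put $\eta=0$, let $V$ be given by Lemma \ref{control}(ii), and set
$$\Psi=\tilde u\ \text{ outside }B,\qquad\Psi=V+\tilde u-\chi_NV\ \text{ in }B\setminus\cN_0.$$
In both cases the two definitions agree on $\partial B\setminus\cN_0$. From now on $C$ may depend on $\eta$, while $C_0$ does not.

In $\Sigma\cap P$ we have $|\nabla V|\le C$. Hence in that set $|V-h|\le C/N$ if $p>2$, and $|V|\le C/N$ if $p<2$. Thus $|\nabla\Psi-\nabla V|\le C$ in $B\setminus\cN_0$. The function $\cG(\nabla V,\nabla\Psi-\nabla V)$ is therefore bounded and supported in $\Sigma$ when $p>2$. When $p<2$ it is at most $Cr^{N(2-p)}$, by \eqref{G} and \eqref{V}. In either case
\begin{equation}\label{defect}
\int_{B\setminus\cN_0}\cG(\nabla V,\nabla\Psi-\nabla V)\,dx\le\frac CN,\qquad
\int_{D_1\setminus B}\cG(\nabla\tilde u,\nabla\Psi-\nabla\tilde u)\,dx\le C_0\eta^2.
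\end{equation}

\medskip\noindent\emph{Step 2: The energy of the correction.} Let $v=\Psi+z$, with $z\in W^{1,p}_0(D_1)$, solve $-\Delta_pv=f$ in $D_1$. Extend $z$ by zero and put
$$\cE=\int_{D_1}\cG(\nabla\Psi,\nabla z)\,dx=\int_{D_1}\big(fz-A(\nabla\Psi)\cdot\nabla z\big)\,dx.$$
Since $D_1\setminus B\subset D_0$, the equations for $u$ and $V$ give
\begin{gather*}
\int_{D_1\setminus B}\big(fz-A(\nabla\tilde u)\cdot\nabla z\big)\,dx=\int_\Gamma\sigma z\,d\mathcal H^{n-1},\\
\int_{B\setminus\cN_0}A(\nabla V)\cdot\nabla z\,dx=\int_\Gamma(A(\nabla V)\cdot x)z\,d\mathcal H^{n-1}.
\end{gather*}
These identities hold for functions in $C_0^\infty(D_1)$ because $u$ and $V$ are $C^1$ near the relevant part of the sphere, and they extend to $z$ by density. Let $j=\sigma-A(\nabla V)\cdot x$, so that $|j|\le C$ on $\Gamma$. Recalling that $f=0$ in $B$, we obtain
\begin{align*}
\cE={}&\int_{D_1\setminus B}\big(A(\nabla\tilde u)-A(\nabla\Psi)\big)\cdot\nabla z\,dx\\
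&+\int_{B\setminus\cN_0}\big(A(\nabla V)-A(\nabla\Psi)\big)\cdot\nabla z\,dx+\int_\Gamma jz\,d\mathcal H^{n-1}.
\end{align*}
By \eqref{young} and \eqref{defect},
\begin{equation}\label{energy}
\cE\le C_0\eta^2+\frac CN+2\Big|\int_\Gamma jz\,d\mathcal H^{n-1}\Big|.
\end{equation}

\medskip\noindent\emph{Step 3: The case $p>2$.} Here the trace of $z$ is small. Since $z=0$ in $B_{6\tau}$, integration along rays gives
$$\int_\Gamma|z|\,d\mathcal H^{n-1}\le C\int_B|\nabla z|\,dx.$$
In $\Sigma$ we use $|\nabla z|^p\lesssim\cG(\nabla\Psi,\nabla z)$. In $B\setminus(\Sigma\cup\cN_0)$ we have $\Psi=V$, so that $|\nabla z|^2\le Cr^{N(p-2)}\cG(\nabla\Psi,\nabla z)$. H\"older's inequality and \eqref{energy} yield
$$\cE\le C_0\eta^2+CN^{-1}+CN^{-\frac{p-1}p}\cE^{1/p}+CN^{-1/2}\cE^{1/2}.$$
Thus $\cE$ is as small as we wish if we choose first $\eta$ small and then $N$ large. By \eqref{Glow} and Poincar\'e's inequality, $\|z\|_{L^p(D_1)}\le C_0\cE^{1/p}$. Since $v-u=z$ on $K$ and $s<p$, we get $\|v-u\|_K\le\ep$. With $\eta$ and $N$ fixed, $\|v\|_{D_1}$ is bounded independently of $k$. This settles the case $p>2$.

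\medskip\noindent\emph{Step 4: The case $p<2$.} Here $j$ is small in a weak sense. The shell $O_\tau=\{1<r<1+\tau\}$ is connected, and $\nabla\Psi$ is bounded in $O_\tau\setminus\cN_0$. Also $z$ vanishes on $O_\tau\cap\cN_0$, which has nonempty interior. By Poincar\'e's inequality and \eqref{Glow},
$$\|z\|_{W^{1,p}(O_\tau)}\le C(\cE^{1/p}+\cE^{1/2}).$$
Consider the functions in the unit ball of $W^{1,p}(O_\tau)$ that vanish on $O_\tau\cap\cN_0$. Their traces form a relatively compact subset of $L^1(\partial B)$ and vanish where $|x'|<6\tau$. So, to any given accuracy in $L^1$, they can be approximated by finitely many functions $\zeta$ admissible in \eqref{flux}. Since $|j|\le C$, it follows from \eqref{flux} that
$$\Big|\int_\Gamma jz\,d\mathcal H^{n-1}\Big|\le o(1)\,(\cE^{1/p}+\cE^{1/2})\qquad\text{as }N\to\infty,$$
uniformly in $k$. Hence \eqref{energy} shows that $\cE\to0$, uniformly in $k$.

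The compact set $K^*=\overline{D_0}\setminus B_{1+\tau}$ contains $K$, and it meets only finitely many components of $D\setminus\overline B$. Since $\RR^n\setminus\overline B$ is connected and $D$ is bounded, each of these components has a boundary point in $\partial D\setminus\overline B$. It therefore contains a ball disjoint from $\overline{D_0}$, on which $z=0$. Moreover,
$$\int_{D\setminus\overline B}\cG(\nabla u,\nabla z)\,dx\le\cE.$$
We apply Lemma \ref{comp} in a relatively compact connected open subset of each such component. This shows that $\|z\|_{K^*}\le\ep$ for large $N$, and in particular $\|v-u\|_K\le\ep$.

Now fix $N$. In $B_{1+\tau}\setminus\cN_0$ we have $|\nabla z|^p\lesssim\cG(\nabla\Psi,\nabla z)+|\nabla\Psi|^p$, and $z=0$ on $\cN_0$. So $z$ is bounded in $W^{1,p}(B_{1+\tau})$. Thus $\|v\|_{D_1}$ is bounded independently of $k$, and the proof is complete.
\end{proof}

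\section{Proof of Theorem \ref{runge}}

We first iterate Proposition \ref{ball} to move singularities out of a given set.

\begin{proposition}\label{push}
Let $K$ be compact and let $D,G$ be bounded open sets with $K\subset D\Subset G$. Let $Z$ be an open set with $\partial D\subset Z\subset\RR^n\setminus K$ such that every component of $Z$ meets $\RR^n\setminus\overline G$. Suppose that $\bff$ is bounded in $L^1(\RR^n)$ and that all $f_k$ vanish in $Z$. If $\bu$ is an $\bff$-solution in $D$ and $\ep>0$, then there is an $\bff$-solution $\bv$ near $\overline G$ with $\sup_k\|v_k-u_k\|_K\le\ep$.
\end{proposition}

\begin{proof}
Call a compact set $E\supset K$ \emph{good} if the conclusion holds for every $\ep>0$ with $E$ in place of $\overline G$. Any compact set between $K$ and a good set is good. By Proposition \ref{ball} and the triangle inequality,
\begin{equation}\label{move}
E\text{ good}\quad\Longrightarrow\quad(E\cup\overline B)\setminus\cN\text{ good},
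\end{equation}
whenever $\overline B\subset Z$ and $\cN\subset Z$ is an open set containing a closed diameter of $B$.

Let $B$ be a ball with $2B\subset Z$, where $\lambda B$ denotes the concentric dilate. We claim that
\begin{equation}\label{shrink}
E\text{ good}\quad\Longrightarrow\quad(E\cup\overline B)\setminus\lambda B\text{ good for every }\lambda\in(0,1).
\end{equation}
Normalize $B$ to be the unit ball, and let $B^\pm=B_{3/5}(\pm e_n/2)$. The set $B^+\cup B^-$ contains the closed diameter of $B$ parallel to $e_n$. The closed diameters of $B^\pm$ parallel to $e_1$ lie in $\frac45B$, because $\frac14+\frac9{25}<\frac{16}{25}$. We apply \eqref{move} to $B$ with $\cN=B^+\cup B^-$, and then to $B^+$ and to $B^-$ with $\cN=\frac45B$. The resulting good set contains $(E\cup\overline B)\setminus\frac45B$. Repeating this with the balls $(\frac45)^iB$, $i\ge1$, we obtain \eqref{shrink}.

Next, join the center of $B$ to a point outside $\overline G$ by a path in $Z$. Along this path choose balls $B=B^0,B^1,\dots,B^m$ with $2B^i\subset Z$, such that the center of $B^i$ lies in $B^{i+1}$ and the center of $B^m$ lies outside $\overline G$. Take $\lambda$ so small that $\lambda B^i\subset B^{i+1}$ for $i<m$ and $\lambda B^m\cap\overline G=\emptyset$. Applying \eqref{shrink} to these balls in turn, we find that
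\begin{equation}\label{sweep}
E\text{ good}\quad\Longrightarrow\quad(E\cup\overline B)\cap\overline G\text{ good}.
\end{equation}

Finally, take a ball $\mathcal B\supset\overline G$. Extend $u_k$ to $\mathcal B\setminus\overline D$ by the solution in $W^{1,p}_0(\mathcal B)$ with datum $f_k$. This gives an $\bff$-solution in $\mathcal B\setminus\partial D$. Cover $\partial D$ by finitely many open balls whose doubles lie in $Z$. The set obtained by removing these balls from $\overline G$ is good. By \eqref{sweep} we can put the balls back one at a time, so $\overline G$ is good.
\end{proof}

For a compact set $K\subset\Om$, let $\widehat K$ be the union of $K$ and those bounded components of $\RR^n\setminus K$ that are contained in $\Om$. This is a compact subset of $\Om$. We call $K$ \emph{full} if $K=\widehat K$; the set $\widehat K$ is always full. If $K$ is full and $G\Subset\Om$, then every component of $\RR^n\setminus K$ meets $\RR^n\setminus\overline G$.

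\begin{lemma}\label{fullK}
Let $K\subset\Om$ be full and let $u$ be $p$-harmonic near $K$. For every $\ep>0$ there is a $p$-harmonic function $v$ in $\Om$ with $\|v-u\|_K\le\ep$.
\end{lemma}

\begin{proof}
Exhaust $\Om$ by full compact sets $K=K_0,K_1,\dots$, each contained in the interior of the next. Put $u^0=u$. Suppose that $u^j$ is $p$-harmonic near $K_j$. We apply Proposition \ref{push} with $\bff=0$, $Z=\RR^n\setminus K_j$, and $K_{j+1}\subset G\Subset\Om$. This gives a function $u^{j+1}$, $p$-harmonic near $K_{j+1}$, with $\|u^{j+1}-u^j\|_{K_j}\le2^{-j-1}\ep$. The sequence $(u^j)$ converges in $L^s_\loc(\Om)$, and hence in $C^1_\loc(\Om)$ by \eqref{C1a}. Its limit is the required function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Since $\Om\setminus D$ is locally compact, it has a compact component if and only if it has a nonempty subset that is both compact and relatively open.

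Assume (ii), and let $K\subset D$ be compact. If $O\subset\Om$ is a bounded component of $\RR^n\setminus K$, then $O\setminus D=\overline O\setminus D$ is compact and relatively open in $\Om\setminus D$. Hence it is empty, and so $\widehat K\subset D$. By Lemma \ref{fullK}, every $p$-harmonic function in $D$ is a limit in $L^s_\loc(D)$ of $p$-harmonic functions in $\Om$. By \eqref{C1a}, the convergence holds in $C^1_\loc(D)$.

Conversely, let $H\ne\emptyset$ be compact and relatively open in $\Om\setminus D$. Then $D\cup H$ is open. Choose $\zeta\in C_0^\infty(D\cup H)$ with $\zeta=1$ near $H$, so that $\nabla\zeta$ has compact support in $D$. The integral $\int A(\nabla v)\cdot\nabla\zeta\,dx$ vanishes for every $v$ that is $p$-harmonic in $\Om$. It does not vanish for a fundamental solution with pole in $H$, which is $p$-harmonic in $D$. So (i) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
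The $p$-harmonic functions in an open set, with the topology of locally uniform convergence, form a separable complete metric space.

(a) Apply Theorem \ref{runge} with $D$ the union of two large balls far apart. It shows that, for each nonempty open set $\mathcal U$ of entire $p$-harmonic functions, the functions having a translate in $\mathcal U$ form a dense set. This set is also open. Now apply Baire's theorem, letting $\mathcal U$ run through a countable base.

(b) For $y\in\partial\Om$ and $m\in\mathbb N$, the functions that exceed $m$ somewhere in $\Om\cap B_{1/m}(y)$ form an open set. To see that it is dense, let $u$ be $p$-harmonic in $\Om$ and let $K$ be full. Take a closed ball $B'\subset(\Om\cap B_{1/m}(y))\setminus K$. Then $K\cup B'$ is full. Apply Lemma \ref{fullK} to the function that equals $u$ near $K$ and $m+1$ near $B'$, and use \eqref{C1a}. We conclude by Baire's theorem, with $y$ in a countable dense subset of $\partial\Om$.
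\end{proof}

\section{Proof of Theorem \ref{exist}}

We may assume that $\Om$ is connected. Exhaust $\Om$ by nonempty connected open sets $O_j\Subset\Om$ such that the full compact sets $K_j=\widehat{\overline{O_j}}$ satisfy $K_j\subset O_{j+1}$. Let $(\rho_k)$ be standard mollifiers, and put $f_k=\rho_k*(\mathbf 1_{O_k}\mu)$. Then $\bff=(f_k)$ satisfies \eqref{fj}.

We shall construct $\bff$-solutions $\bu^j$ in $O_{j+1}$, for $j\ge2$, such that
\begin{equation}\label{cauchy}
\limsup_{k\to\infty}\|u^{j+1}_k-u^j_k\|_{\overline{O_{j-1}}}\le2^{-j}.
\end{equation}
For $\bu^2$ we take the solutions of the Dirichlet problems in $O_3$ with zero boundary values. Suppose that $\bu=\bu^j$ is given, and write $K=K_j$ and $G=O_{j+2}$. Choose $d>0$ such that $D=\{\dist(\cdot,K)<d\}$ satisfies $D\Subset O_{j+1}$ and $|\mu|(\partial D)=0$. Let $\eta>0$ be small.

\medskip\noindent\emph{Step 1: Tubes of small measure.} Let $\mu_0$ be the restriction of $|\mu|$ to $\overline G$. Cover $\partial D$ by finitely many open balls whose closures miss $K$ and have a union of $\mu_0$-measure less than $\eta/2$. Since $K$ is full, each of these balls can be joined to $\RR^n\setminus\overline G$ by a polygonal path in $\RR^n\setminus K$. As $n\ge2$, such a path has Lebesgue measure zero. By Fubini's theorem, almost every translate of it is $\mu_0$-null. After small translations we may thus assume that the paths are $\mu_0$-null.

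Let $Z$ be the union of the balls and of thin open neighborhoods of the paths. Then $Z$ is as in Proposition \ref{push}, and $\mu_0(\overline Z)<\eta$. Set $f'_k=f_k\mathbf 1_{G\setminus Z}$. By \eqref{fj}, the numbers $\|f_k-f'_k\|_{L^1(G)}$ are bounded, and they are less than $\eta$ for large $k$.

\medskip\noindent\emph{Step 2: Removing the mass in the tubes.} Let $u'_k\in u_k+W^{1,p}_0(D)$ solve $-\Delta_pu'_k=f'_k$ in $D$. We apply Remark \ref{L1} and Lemma \ref{comp} in a connected open set $O$ with $\overline D\subset O\Subset O_{j+1}$. The difference $u'_k-u_k$, extended by zero, vanishes on a fixed ball in $O$. Hence $\bu'$ is an $\bff'$-solution in $D$, and
$$\limsup_k\|u'_k-u_k\|_K\le\omega_1(\eta).$$
Here $\omega_1(0+)=0$, and the function $\omega_1$ does not depend on $Z$. By Proposition \ref{push} there is an $\bff'$-solution $\bv'$ near $\overline G$ with $\sup_k\|v'_k-u'_k\|_K\le\eta$.

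\medskip\noindent\emph{Step 3: Restoring the mass.} Let $v_k\in v'_k+W^{1,p}_0(G)$ solve $-\Delta_pv_k=f_k$ in $G$. We use Remark \ref{L1} and Lemma \ref{comp} twice, each time with $v'_k$ in the role of $u$.

First we use them in a connected neighborhood of $\overline G$. This shows that $\sup_k\|v_k\|_G<\infty$, so $\bv$ is an $\bff$-solution in $G$. The bound obtained here may be very large, since it depends on the size of $\bv'$ in the tubes.

Second, we use them in $O_j\subset K$. By Step 2, for small $\eta$ and large $k$,
$$\|f'_k\|_{L^1(O_j)}+\|v'_k\|_{O_j}\le L,$$
where $L$ is independent of $\eta$ and $Z$. So there are constants $c_k$ with
$$\limsup_k\|v_k-c_k-v'_k\|_{\overline{O_{j-1}}}\le\omega_2(\eta),$$
where $\omega_2(0+)=0$ and $\omega_2$ does not depend on $Z$. The $c_k$ are bounded, since $v_k$ and $v'_k$ are bounded in $L^s(O_{j-1})$. Thus $u^{j+1}_k=v_k-c_k$ defines an $\bff$-solution in $G$. It satisfies \eqref{cauchy} once $\omega_1(\eta)+\eta+\omega_2(\eta)\le2^{-j}$.

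\medskip\noindent\emph{Step 4: Passing to the limit.} By \eqref{cauchy}, for each $i$ there is a constant $C_i$ such that
$$\limsup_k\|u^j_k\|_{O_i}\le C_i\qquad\text{for all }j>i.$$
Choose $k_j\uparrow\infty$ such that $w_j:=u^j_{k_j}$ satisfies $\|w_j\|_{O_i}\le C_i+1$ for all $i<j$. Then $-\Delta_pw_j=f_{k_j}$ in $O_{j+1}$, and the bounds of Lemma \ref{cacc} hold for $w_j$ on every compact subset of $\Om$, uniformly for large $j$.

The remaining compactness argument is the usual one \cite{BG,B6}. The truncations $T_\lambda(w_j)$ are bounded in $W^{1,p}_\loc(\Om)$. So a subsequence of $(w_j)$ converges a.e. to a finite function $u$ with $T_\lambda(u)\in W^{1,p}_\loc(\Om)$ for all $\lambda$. Let $0\le\phi\in C_0^\infty(\Om)$ and $t>0$. Testing the difference of two equations with $\phi\,T_t(w_i-w_j)$ gives
$$\int_{\{|w_i-w_j|<t\}}\phi\,\cG(\nabla w_j,\nabla w_i-\nabla w_j)\,dx\le C(\phi)\,t.$$
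Since the gradients are locally bounded in $L^{s_2}$, it follows from \eqref{G} that $(\nabla w_j)$ is locally Cauchy in measure. Its limit is $\nabla u$, by the weak convergence of the truncations. As $s_2>p-1$, Vitali's theorem gives $A(\nabla w_j)\to A(\nabla u)$ in $L^1_\loc(\Om)$. Thus $u$ is an approximable solution of \eqref{eq}.

If $\mu\in L^\infty_\loc(\Om)$, the $f_k$ are locally uniformly bounded, and $u\in C^{1,\alpha}_\loc(\Om)$ by \eqref{C1a}. If $\mu\ge0$, the $w_j$ are supersolutions. Being bounded in $L^s_\loc$, they are locally uniformly bounded below. Hence, for each $\lambda$, the limit $\min\{u,\lambda\}$ of the supersolutions $\min\{w_j,\lambda\}$ is a supersolution. The lower semicontinuous regularization of $u$ is therefore $p$-superharmonic; see \cite[Chapters 3 and 7]{HKM}. This completes the proof. \qed

\begin{remark}
Lemma \ref{wave} uses the homogeneity and the rotational symmetry of the $p$-Laplacian. We do not know whether Theorems \ref{exist} and \ref{runge} hold for the general operators $\dv A(x,\nabla u)$ of \cite{NP} when $p\ne2$.
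\end{remark}

\end{document}
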